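\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Spec}{\mathrm{Spec}}

\title{K-stability of smooth Fano complete intersections of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth Fano complete intersection of dimension at least $3$ and multidegree $(d_1,\ldots,d_c)$ is K-stable if its index does not exceed the mean of the degrees $d_j$ taken with weights $1-1/d_j$. No generality assumption is made, and the codimension is arbitrary. In particular, every smooth Fano complete intersection of index one or two admits a K\"ahler--Einstein metric. For larger index, we bound the stability threshold from below. The proof extends a destabilizing valuation to the ambient projective space, and then uses the limits of constant vector fields to perturb it.
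\end{abstract}

\maketitle

\tableofcontents

All varieties in this paper are defined over $\mathbb{C}$.

\section{Introduction}
\label{section:intro}

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable \cite{CDS,Tian}. This condition is algebraic, but it remains hard to check on a given variety, even one defined by very simple equations. The basic test case is a smooth complete intersection
$$
X=\{f_1=\cdots=f_c=0\}\subset\mathbb{P}^{n+c},\qquad \deg f_j=d_j\geqslant 2,
$$
whose index $r=n+c+1-\sum d_j$ is positive. It is conjectured that $X$ is K-stable unless it is a quadric, see \cite[Problem~6]{XZ} and \cite[Conjectures~1.1 and~1.2]{CDG}. For a general $X$ of any multidegree, this is a theorem of Campo, DeVleming and Duarte Guerreiro \cite{CDG}. The difficulty lies in treating all smooth members of a family.

For hypersurfaces, this has been done in index one by Fujita \cite{Fujita}, and in index two or for $n\geqslant r^3$ by Abban and Zhuang \cite{AZ1,AZ2}. It has also been done for cubics, for quartics, and for hypersurfaces of degree $d\geqslant 5$ with $n\leqslant 2d$, see the preprint of K.~Liu and H.~Xu \cite{LX} and the references there. Much less is available when $c\geqslant 2$. Apart from surfaces, the cases treated so far are
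\begin{enumerate}
\item intersections of two quadrics \cite{AGP};
\item 3-folds \cite{Zhuang,AZ2};
\item complete intersections of index one with $n\geqslant 10c$ \cite{Zhuang};
\item complete intersections of index one and bidegree $(2,n)$ \cite{Hu}.
\end{enumerate}

In this paper, we prove the conjecture in a range of indices that grows with the degrees and imposes no restriction on the codimension. Set
$$
\kappa=\sum_{j=1}^c\Big(1-\frac{1}{d_j}\Big),\qquad \mu=\frac{1}{\kappa}\sum_{j=1}^c(d_j-1).
$$
Thus $\mu$ is the mean of $d_1,\ldots,d_c$ with weights $1-1/d_j$. These weights increase with $d_j$, so $\mu$ is at least the arithmetic mean of the degrees. In particular, $\mu\geqslant 2$. Note also that $n+1=r+\kappa\mu$.

\begin{mainthm}
\label{theorem:A}
Let $X$ be a smooth Fano complete intersection of dimension $n\geqslant 3$. Suppose that $r\leqslant\mu$ or, equivalently, that $n+1\geqslant(1+\kappa)r$. Then $X$ is K-stable.
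\end{mainthm}

The assumption $n\geqslant 3$ cannot be dropped: a smooth quadric surface has $r=\mu=2$ and is not K-stable. For an arbitrary index, the same method estimates the stability threshold.

\begin{mainthm}
\label{theorem:B}
Let $X$ be a smooth Fano complete intersection of dimension $n\geqslant 3$. Then
$$
\delta(X)\geqslant\min\Big\{1,\frac{n+1}{(1+\kappa)r}\Big\}.
$$
\end{mainthm}

Since $\mu\geqslant 2$, Theorem~\ref{theorem:A} contains the cases (2), (3) and (4) above, and it has the following consequence.

\begin{corollary}
\label{corollary:index-two}
Every smooth Fano complete intersection of dimension at least $3$ and index one or two is K-stable.
\end{corollary}

\begin{example}
\label{example:ranges}
If all equations have degree $d$, then $\mu=d$, and $X$ is K-stable for $r\leqslant d$. If $X$ has bidegree $(2,d)$, then $\mu=\frac{2d^2}{3d-2}$, and $X$ is K-stable for $r\leqslant\frac{2d}{3}$. In dimension $4$, the only families outside the range of Theorem~\ref{theorem:A} are quadrics, cubics and intersections of two quadrics. Hence, by \cite{Liu,AGP}, all smooth Fano complete intersection 4-folds are K\"ahler--Einstein.
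\end{example}

\begin{remark}
\label{remark:open}
We do not prove the conjecture for $r>\mu$. All our constructions work for every index, and they lead to two alternatives. The second one (Lemma~\ref{lemma:small-rank}) is incompatible with K-instability whatever the index is. The first one (Lemma~\ref{lemma:large-rank}) only yields the inequality in Theorem~\ref{theorem:B}.
\end{remark}

Let us outline the proof. If $X$ is not K-stable, then $\delta(X)$ is computed by a divisorial valuation $v$ with finitely generated graded ring. We extend $v$ to a valuation $w$ on $\mathbb{P}^{n+c}$ by giving weight $t$ to every differentiation, and we take $t$ as small as flatness allows. The valuation $w$ degenerates $\mathbb{A}^{n+c+1}$ to a cone $Y$, which is K-semistable with a suitable boundary. Constant vector fields degenerate to commuting vector fields of degree $-1$ on $Y$, which span a distribution of rank at least $c$. If this rank exceeds $c$, we test K-semistability of $Y$ on the degree along the leaves. If it equals $c$, the minimality of $t$ forces a pole along a component of a hyperplane section, and this pole gives another test.

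The use of a basis adapted to two filtrations, combined with inversion of adjunction, is due to Abban and Zhuang \cite{AZ1}. Estimating orders of vanishing by differentiation is an old idea, see \cite{ELN}, which Cheltsov and Ross \cite{CR} have recently applied to K-stability of moduli spaces of bundles. The behavior of the hyperplane system on K-semistable limits also plays a central role in \cite{Liu,LX}.

\medskip
\noindent\textbf{Structure of the paper.}
In Section~\ref{section:preliminaries}, we state the results on K-stability that we need and rephrase them for cones. In Section~\ref{section:extension}, we construct the valuation $w$ and the cone $Y$. In Section~\ref{section:fields}, we study vector fields on $Y$. Theorems~\ref{theorem:A} and~\ref{theorem:B} are proved in Section~\ref{section:proofs}.

\section{Preliminaries}
\label{section:preliminaries}

We set $N=n+c$ and $M=N+1$. Let $P=\mathbb{C}[x_0,\ldots,x_N]$, let $R=P/(f_1,\ldots,f_c)$, and let $H$ be the hyperplane class.

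A valuation $\eta$ of a graded domain $G=\bigoplus G_m$ is \emph{homogeneous} if $\eta(\sum s_m)=\min\eta(s_m)$ whenever $s_m\in G_m$. Negative values are allowed. For such a valuation, we set
$$
S(\eta)=\lim_{m\to\infty}\frac{1}{m\dim G_m}\max\sum_i\eta(s_i),
$$
where the maximum runs over all bases $\{s_i\}$ of $G_m$, and $m$ is sufficiently divisible. The maximum is attained on any basis adapted to the filtration defined by $\eta$. Recall that any two filtrations of a finite-dimensional vector space have a common adapted basis.

A divisorial valuation on $X$ or on $\mathbb{P}^N$ will be identified with the homogeneous valuation of $R$ or of $P$ given by the order of vanishing of forms. Then $S$ is the usual expected order of vanishing, computed with respect to $H$. For a klt pair $(X,\Theta)$, we write
$$
\delta(X,\Theta;H)=\inf_v\frac{A_{X,\Theta}(v)}{S(v)},
$$
where $v$ runs over divisorial valuations. If $-K_X-\Theta\sim_{\mathbb{Q}}aH$ with $a>0$, then $\delta(X,\Theta)=\frac{1}{a}\delta(X,\Theta;H)$. The pair is K-semistable if and only if $\delta(X,\Theta)\geqslant 1$, and it is K-stable if and only if $\delta(X,\Theta)>1$ \cite{FujitaVal,Li,BJ,LXZ}.

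Let $\delta_m$ be the infimum of the log canonical thresholds on $(X,\Theta)$ of the $m$-basis type divisors $\frac{1}{m\dim R_m}\sum\dv(s_i)$, where $\{s_i\}$ is a basis of $R_m$. Then $\delta_m>0$, and $\delta_m$ converges to $\delta(X,\Theta;H)$ \cite{BJ,Xu}.

\begin{theorem}[{\cite[Theorems~1.2 and~1.8]{LXZ}}]
\label{theorem:LXZ}
Let $(V,\Theta)$ be a log Fano pair with $\delta=\delta(V,\Theta)\leqslant 1$. Then $\delta$ is rational and is computed by a prime divisor over $V$. Moreover, if $q$ is sufficiently divisible and $D\in|-q(K_V+\Theta)|$ is general, then $(V,\Theta+\frac{1-\delta}{q}D)$ is K-semistable.
\end{theorem}

\begin{theorem}[{\cite[Theorem~4.1]{BX}, \cite[Lemma~3.1]{LWX}}]
\label{theorem:BX}
Let $(V,\Theta)$ be a K-semistable log Fano pair, and let $E$ be a prime divisor over $V$ with $\beta(E)=0$. Then $\ord_E$ has finitely generated graded ring, and it induces a special test configuration with zero Futaki invariant. The central fiber of this test configuration is a K-semistable log Fano pair.
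\end{theorem}

Since $\mathbb{P}^N$ is K-polystable, it follows that every divisorial valuation $w$ on $\mathbb{P}^N$ satisfies
\begin{equation}
\label{equation:PN}
A_{\mathbb{P}^N}(w)\geqslant MS(w),
\end{equation}
and that equality holds only if $w$ is monomial in suitable linear coordinates.

We will compute log discrepancies by means of volume forms. Let $K$ be a function field of dimension $M$, and let $\Omega$ be a nonzero rational $M$-form. For a divisorial valuation $\eta=q\cdot\ord_F$ of $K$, set $A(\eta)=q(1+\ord_F\Omega)$. Choose $h_1,\ldots,h_M\in K$ whose initial forms in $\gr_\eta K$ are algebraically independent. Then the forms $dh_i/h_i$ are a basis of $\Omega^1(\log F)$ at the generic point of $F$. Therefore, we have
\begin{equation}
\label{equation:log-forms}
A(\eta)=\eta\Big(\Omega\Big/\frac{dh_1}{h_1}\wedge\cdots\wedge\frac{dh_M}{h_M}\Big)
\qquad\text{and}\qquad
\eta\Big(h_i\frac{\partial s}{\partial h_i}\Big)\geqslant\eta(s)\ \text{ for all } s\in K.
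\end{equation}

\begin{lemma}
\label{lemma:cone}
Let $\Delta=\sum b_i\,\dv(g_i)$, where $g_i\in P$ are homogeneous. Suppose that $(\mathbb{P}^N,\Delta)$ is a K-semistable log Fano pair with $-K_{\mathbb{P}^N}-\Delta\sim_{\mathbb{Q}}aH$. Let $w$ be a $\mathbb{Z}$-valued divisorial valuation such that $A_{\mathbb{P}^N,\Delta}(w)=aS(w)$. Then $Y=\Spec(\gr_wP)$ is a normal variety, and its smooth locus carries a nowhere vanishing volume form $\Omega$ of degree $M$. For every homogeneous divisorial valuation $\eta$ of $\mathbb{C}(Y)$, one has
$$
A(\eta)-\sum b_i\,\eta(\bar g_i)\geqslant aS(\eta),
$$
where $\bar g_i$ is the initial form of $g_i$, and $A$ is defined using $\Omega$.
\end{lemma}

\begin{proof}
Consider the Rees algebra $\mathcal{P}=\bigoplus_{i\in\mathbb{Z}}\{s\in P\mid w(s)\geqslant i\}\tau^{-i}$. By Theorem~\ref{theorem:BX}, it is finitely generated, and $\mathrm{Proj}(\mathcal{P})$ is a special test configuration. The normal variety $\Spec(\mathcal{P})$ is a finite cover, \'etale in codimension one, of a relative affine cone over this test configuration. Hence it is plt with the boundary given by $Y=\{\tau=0\}$ and the closure of the cone over $\Delta$. In particular, $Y$ is normal.

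Write $dx=dx_0\wedge\cdots\wedge dx_N$. The valuation $\ord_Y$ is the Gauss extension of $w$ that takes the value $1$ on $\tau$. So the form
\begin{equation}
\label{equation:Rees-form}
\tau^{-A_{\mathbb{P}^N}(w)}dx\wedge d\tau
\end{equation}
has neither zeros nor poles in codimension one on $\Spec(\mathcal{P})$. It induces $\Omega$ by adjunction.

If we add $q\cdot\deg$ to the values of $\eta$ on homogeneous elements, where $q\in\mathbb{Q}$, then both sides of the required inequality increase by $qa$. Thus we may assume that $\eta$ is trivial, or that it has a center on $Y$ other than the vertex. In the first case, there is nothing to prove. In the second case, $\eta$ is induced by a divisorial valuation on $\mathrm{Proj}(\gr_wP)$, and the inequality is the valuative criterion for the central fiber, which is K-semistable.
\end{proof}

\section{Extension of the destabilizing valuation}
\label{section:extension}

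From now on, $X$ is a smooth Fano complete intersection of dimension $n\geqslant 3$. To pass from K-semistability to K-stability, we will need a small boundary. So we fix a nonzero linear form $z$ and a rational number $\varepsilon\geqslant 0$ such that $(X,\varepsilon\,\dv(z))$ is a log Fano pair. Set
$$
\lambda=\delta\big(X,\varepsilon\,\dv(z);H\big),\qquad \gamma=r-\varepsilon-\lambda,\qquad \sigma=\frac{\lambda}{n+1}.
$$
In Sections~\ref{section:extension} and~\ref{section:fields}, we assume that this pair is not K-stable, which means that $\gamma\geqslant 0$. Note that $0<\sigma<1$.

By Theorem~\ref{theorem:LXZ}, there is a $\mathbb{Z}$-valued divisorial valuation $v$ on $X$ such that
\begin{equation}
\label{equation:minimizer}
A_X(v)-\varepsilon v(z)=\lambda S(v).
\end{equation}
Let $Z\subset X$ be its center. Take a general form $g\in P$ of sufficiently divisible degree $q$, and set
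$$
\Gamma=\varepsilon\,\dv(z)+\frac{\gamma}{q}\,\dv(g).
$$
Then $v(g)=0$, the pair $(X,\Gamma\vert_X)$ is K-semistable, and $-K_X-\Gamma\vert_X\sim_{\mathbb{Q}}\lambda H$. By Theorem~\ref{theorem:BX}, the domain $\bar R=\gr_vR$ is finitely generated.

\subsection{A K-semistable pair on the ambient space}

Set
$$
\Delta=\Gamma+\sum_{j=1}^c\Big(1-\frac{\sigma}{d_j}\Big)\dv(f_j).
$$
Then $-K_{\mathbb{P}^N}-\Delta\sim_{\mathbb{Q}}(\lambda+c\sigma)H=\sigma MH$. The next lemma is a version of the K-semistability of projective cones, cf.\ \cite{LL}. We prove it by the method of \cite{AZ1}.

\begin{lemma}
\label{lemma:ambient}
The pair $(\mathbb{P}^N,\Delta)$ is a K-semistable log Fano pair.
\end{lemma}

\begin{proof}
Let $C_j=\{f_1=\cdots=f_j=0\}\subset\mathbb{A}^M$. The singular locus of $C_j$ meets $C_c$ only at the origin, so it has dimension at most $c-j$. Hence $C_j$ is normal and irreducible.

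Given a nonzero $s\in P_m$, divide it by the largest possible power $f_1^{a_1}$ and restrict the quotient to $C_1$. Then divide by the largest possible power $f_2^{a_2}$ and restrict to $C_2$, and so on. This gives an exponent $a\in\mathbb{Z}_{\geqslant 0}^c$ and a nonzero leading term in $R_{m_a}$, where $m_a=m-\sum a_jd_j$. The lexicographic order on exponents defines a filtration of $P_m$ with graded pieces $R_{m_a}$.

Let $u$ be a divisorial valuation on $\mathbb{P}^N$. Choose a basis of $P_m$ adapted both to this filtration and to $u$, and let $\Phi$ be the product of its elements. Let $(\alpha_1,\ldots,\alpha_c)$ be the exponent of $\Phi$, and let $\phi$ be its leading term. Then $\alpha_j=\sum_{i\geqslant 1}\dim P_{m-id_j}$, so that
\begin{equation}
\label{equation:limits}
\frac{\alpha_j}{m\dim P_m}\longrightarrow\frac{1}{Md_j},\qquad
\frac{\deg\phi}{m\dim P_m}\longrightarrow\frac{n+1}{M}
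\end{equation}
as $m\to\infty$. Moreover, $\dv(\phi)=\sum_a(m_a\dim R_{m_a})D_a$, where $D_a$ is an $m_a$-basis type divisor on $X$. The terms with bounded $m_a$ contribute $o(m\dim P_m)$ to the sum of the coefficients.

Fix a rational number $0<b<1$, and set $\theta=b\sigma M/(m\dim P_m)$. Then $\theta\deg\phi$ tends to $b\lambda$, while the thresholds $\delta_m$ of the pair $(X,\Gamma\vert_X)$ tend to $\lambda$. By convexity, the pair $(X,\Gamma\vert_X+\theta\,\dv(\phi))$ is log canonical for $m\gg 0$. Its boundary is $\mathbb{Q}$-linearly equivalent to $r'H$ with $r'<r$, so the affine cone over this pair is log canonical as well. By \eqref{equation:limits}, we also have
$$
1-\frac{\sigma}{d_j}+\theta\alpha_j\leqslant 1
$$
for $m\gg 0$. Now apply inversion of adjunction \cite{Kawakita} to each of the Cartier divisors in the chain $C_c\subset\cdots\subset C_1\subset\mathbb{A}^M$. We find that the cone over $(\mathbb{P}^N,\Delta+\theta\,\dv(\Phi))$ is log canonical near the origin, and hence everywhere. Thus $A_{\mathbb{P}^N,\Delta}(u)\geqslant\theta u(\Phi)$. Letting $m\to\infty$ and then $b\to 1$, we get $A_{\mathbb{P}^N,\Delta}(u)\geqslant\sigma MS(u)>0$. So the pair is klt and K-semistable.
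\end{proof}

\subsection{The valuation $w$}

Let $y_0,\ldots,y_N$ be new variables of degree $1$, and consider the injective homomorphism
$$
P\longrightarrow R[y_0,\ldots,y_N],\qquad s\longmapsto s(x+y).
$$
For a rational number $t\geqslant 0$, extend $v$ to $R[y]$ by giving weight $t$ to every $y_i$, and let $w_t$ be the restriction of this valuation to $P$. Explicitly,
$$
w_t(s)=\min_\alpha\big\{v(\partial^\alpha s)+t|\alpha|\big\},
$$
where we apply $v$ to a polynomial through its image in $R$. The valuation $w_t$ is homogeneous, it does not depend on the choice of linear coordinates, and $w_t(s)\leqslant v(s)$.

For a nonzero $h\in R_m$, let $t(h)$ be the least $t\geqslant 0$ for which $h$ has a lift $s\in P_m$ with $w_t(s)=v(h)$. This minimum exists and is rational. Indeed, for a given lift, the least such $t$ is a non-negative fraction with numerator at most $v(h)$ and denominator at most $\max\{1,m\}$.

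Let $h_1,\ldots,h_l\in R$ be homogeneous elements whose initial forms generate $\bar R$. Every homogeneous $h\in R$ is a linear combination of monomials in $h_1,\ldots,h_l$ of value at least $v(h)$. Lifting these monomials, we get
\begin{equation}
\label{equation:generators}
t(h)\leqslant\max_i t(h_i).
\end{equation}
Therefore, we can set
$$
t=\max_h t(h),\qquad w=w_t,\qquad \bar P=\gr_wP.
$$
Every nonzero form has a derivative that is a nonzero constant, so the valuation $w_0$ is trivial. Hence $t>0$. Replacing $v$ by a multiple, we may assume that $t$ is an integer.

The rings $\bar P$ and $\bar R$ are bigraded by degree and by weight. By construction, $\bar P$ is a subring of $\bar R[y]$, and setting $y=0$ gives a surjection $\bar P\to\bar R$. In weight zero, both rings equal the homogeneous coordinate ring $Q$ of $Z$. Let $J_{ij}\in Q$ be the restriction of $\partial f_j/\partial x_i$ to $Z$. Since $X$ is smooth, the matrix $J=(J_{ij})$ has rank $c$ at every point of $Z$. In particular, $w(f_j)=t$, and the initial form of $f_j$ is
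$$
\bar f_j=\sum_{i=0}^NJ_{ij}y_i.
$$

\begin{lemma}
\label{lemma:flat}
The ring $\bar P$ is free over the polynomial ring $\mathbb{C}[\bar f_1,\ldots,\bar f_c]$, and $\bar P/(\bar f_1,\ldots,\bar f_c)=\bar R$. The valuation $w$ is a divisorial valuation on $\mathbb{P}^N$, and
$$
A_{\mathbb{P}^N}(w)=A_X(v)+ct,\qquad MS(w)=(n+1)S(v)+t\sum_{j=1}^c\frac{1}{d_j}.
$$
\end{lemma}

\begin{proof}
Choose a homogeneous basis $\{h_\beta\}$ of $R$ adapted to $v$, and choose lifts $s_\beta\in P$ with $w(s_\beta)=v(h_\beta)$. In $\bar R[y]$, the term of lowest degree in $y$ of the element $\bar f^a\bar s_\beta$ is $\bar f^a\bar h_\beta$. The linear forms $\bar f_j$ are independent over the fraction field of $\bar R$, so the elements $\bar f^a\bar s_\beta$ are linearly independent. Comparing Hilbert series, we see that they form a basis of $\bar P$. This proves the first assertion. Together with \eqref{equation:limits}, it also gives the formula for $S(w)$.

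In particular, $\bar P$ is finitely generated of dimension $M$. Since $w$ is $\mathbb{Z}$-valued and non-trivial, it is divisorial. It is induced from $\mathbb{P}^N$, because $\min w(x_i)=0$.

Let $\mathcal{P}$ and $\mathcal{R}$ be the Rees algebras of $w$ and $v$, and set $\widetilde f_j=\tau^{-t}f_j$. The basis $\{f^as_\beta\}$ shows that $\mathcal{R}=\mathcal{P}/(\widetilde f_1,\ldots,\widetilde f_c)$. Thus $\tau,\widetilde f_1,\ldots,\widetilde f_c$ is a regular system of parameters of $\Spec(\mathcal{P})$ at the generic point of $\Spec(\bar R)$. The form \eqref{equation:Rees-form} generates the canonical sheaf at this point. Dividing it by $\widetilde f_1\cdots\widetilde f_c$ and taking the residue, we see that
$$
\tau^{ct-A_{\mathbb{P}^N}(w)}\,\mathrm{Res}\frac{dx}{f_1\cdots f_c}\wedge d\tau
$$
generates the canonical sheaf of $\Spec(\mathcal{R})$ at the same point. On the other hand, $\mathrm{Res}\frac{dx}{f_1\cdots f_c}$ is a nowhere vanishing volume form on $\Spec(R)\setminus\{0\}$, so its product with $d\tau$ vanishes to order $A_X(v)$ along $\Spec(\bar R)$. This gives $A_X(v)=A_{\mathbb{P}^N}(w)-ct$.
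\end{proof}

Linear forms on $X$ have unique lifts, so $w$ and $v$ agree on $P_1$. In particular, $w(z)=v(z)$. We also have $w(g)=0$. Using Lemma~\ref{lemma:flat} and \eqref{equation:minimizer}, we compute
$$
A_{\mathbb{P}^N,\Delta}(w)=A_X(v)-\varepsilon v(z)+\sigma t\sum_{j=1}^c\frac{1}{d_j}=\sigma MS(w).
$$
Hence Lemmas~\ref{lemma:cone} and~\ref{lemma:ambient} give the following result.

\begin{corollary}
\label{corollary:test}
The variety $Y=\Spec(\bar P)$ is normal, and every homogeneous divisorial valuation $\eta$ of the field $K=\mathbb{C}(Y)$ satisfies
\begin{equation}
\label{equation:test}
A(\eta)-\sum_{j=1}^c\Big(1-\frac{\sigma}{d_j}\Big)\eta(\bar f_j)-\frac{\gamma}{q}\,\eta(\bar g)-\varepsilon\eta(\bar z)\geqslant\sigma MS(\eta).
\end{equation}
\end{corollary}

\section{Vector fields on the degeneration}
\label{section:fields}

The derivations $\bar\partial_i=\partial/\partial y_i$ of $\bar R[y]$ preserve $\bar P$. Indeed, $\bar\partial_i\bar s$ is the class of $\partial s/\partial x_i$ in weight $w(s)-t$. These derivations commute, and they have degree $-1$ and weight $-t$. They annihilate $Q$, and $\bar\partial_i\bar f_j=J_{ij}$. Let $\rho$ be the dimension of their span over $K$. Since $J$ has rank $c$, we have $\rho\geqslant c$.

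Any derivation of $\bar P$ of negative degree is locally nilpotent, so it generates an action of $\mathbb{G}_a$ on $Y$. This action preserves $\Omega$, because all units of $\bar P$ are constant and $\mathbb{G}_a$ has no non-trivial characters.

\subsection{The degree along the leaves}

Let $\theta=(\theta_1,\ldots,\theta_p)$ be commuting derivations of $\bar P$ of degree $-1$. For a nonzero $s\in\bar P$, set
$$
\deg_\theta(s)=\max\big\{|\alpha|\ \big\vert\ \theta^\alpha s\ne 0\big\}.
$$
Then $-\deg_\theta$ is a homogeneous valuation.

\begin{lemma}
\label{lemma:degree}
One has $MS(-\deg_\theta)\geqslant-p$. If every $\theta_i$ annihilates $\bar P_1$, then this inequality is strict.
\end{lemma}

\begin{proof}
Order multi-indices by total degree, and then lexicographically. Assign to a nonzero $s\in\bar P_m$ the largest $\alpha$ with $\theta^\alpha s\ne 0$. This defines a filtration of $\bar P_m$ that refines the one given by $\deg_\theta$. Denote its graded pieces by $G_{m,\alpha}$. If $\alpha_i>0$, then $\theta_i$ induces an injection $G_{m,\alpha}\to G_{m-1,\alpha-e_i}$, where $e_i$ is the $i$-th unit vector. Therefore, we have
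$$
\sum_\alpha\alpha_i\dim G_{m,\alpha}=\sum_{l\geqslant 1}\sum_{\alpha_i\geqslant l}\dim G_{m,\alpha}\leqslant\sum_{l\geqslant 1}\dim P_{m-l}=\frac{m}{M}\dim P_m.
$$
Summing over $i$, we obtain the first assertion.

Suppose that every $\theta_i$ annihilates $\bar P_1$. Then $\deg_\theta(s)<\deg(s)$ for every homogeneous $s$ of positive degree. Since $\bar P$ is finitely generated, there is $b>0$ such that $\deg_\theta(s)\leqslant(1-b)\deg(s)$ for all homogeneous $s$. So the terms with $l>(1-b)m$ can be omitted from the sums above. This gives $MS(-\deg_\theta)\geqslant-p(1-b^M)$.
\end{proof}

\begin{lemma}
\label{lemma:large-rank}
Suppose that $\rho>c$. Then
$$
\sigma(1+\kappa)\geqslant 1-\varepsilon.
$$
If every $\bar\partial_i$ annihilates $\bar P_1$, then this inequality is strict.
\end{lemma}

\begin{proof}
Choose $\theta_1,\ldots,\theta_\rho$ among the $\bar\partial_i$ that are linearly independent over $K$. They generate a generically free action of $\mathbb{G}_a^\rho$. So, if $K_0$ is the field of invariants, then $K=K_0(u_1,\ldots,u_\rho)$ with $\theta_i=\partial/\partial u_i$, and $\bar P\subset K_0[u_1,\ldots,u_\rho]$.

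Set $\eta=-\deg_\theta$. This is the divisorial valuation that is trivial on $K_0$ and equals minus the degree in $u_1,\ldots,u_\rho$. Since $\Omega$ is invariant, we have $\Omega=du_1\wedge\cdots\wedge du_\rho\wedge\omega$ for a top-degree form $\omega$ of $K_0$. Then \eqref{equation:log-forms} gives $A(\eta)=-\rho$. Moreover, we have $\eta(\bar f_j)\geqslant-1$, $\eta(\bar z)\geqslant-1$ and $\eta(\bar g)=0$. By \eqref{equation:test} and Lemma~\ref{lemma:degree}, we get
$$
-\rho+c-\sigma\sum_{j=1}^c\frac{1}{d_j}+\varepsilon\geqslant-\sigma\rho.
$$
In other words, $\sigma\kappa+\varepsilon\geqslant(1-\sigma)(\rho-c)$. The right-hand side is at least $1-\sigma$, which proves the inequality. Its strictness follows from Lemma~\ref{lemma:degree}.
\end{proof}

\subsection{Poles}

Now we suppose that $\rho=c$. Then the $K$-span of the $\bar\partial_i$ has a unique basis $D_1,\ldots,D_c$ such that $D_j\bar f_j=1$ and $D_j\bar f_i=0$ for $i\ne j$. Inverting any nonzero maximal minor of $J$, we can write
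\begin{equation}
\label{equation:D}
D_j=\sum_{i=0}^Na_{ij}\bar\partial_i,
\end{equation}
where the $a_{ij}$ are rational sections of $\mathcal{O}_Z(1-d_j)$ that are regular wherever this minor does not vanish. In particular, the derivations $D_j$ are bihomogeneous, they commute, and they annihilate $Q$.

\begin{lemma}
\label{lemma:pole}
Suppose that $\rho=c$. Then the following assertions hold:
\begin{itemize}
\item[$\mathrm{(1)}$] for every $\ell\in Q_1$ and every $j$, the derivation $\ell^{d_j-1}D_j$ preserves $\bar P$;
\item[$\mathrm{(2)}$] some $D_j$ has a pole along a prime divisor in $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B\subset Y$ be a prime divisor. Since $Z$ is projective, the restriction of $\ord_B$ to $\mathbb{C}(Z)\subset K$ has a center on $Z$. Some maximal minor of $J$ does not vanish at the generic point of this center, and we use this minor in \eqref{equation:D}. Then each $\ell^{d_j-1}a_{ij}$ is a rational function on $Z$ that is regular at this point, so $\ord_B(\ell^{d_j-1}a_{ij})\geqslant 0$. Since $Y$ is normal, this proves (1).

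Suppose that (2) fails. Then the $D_j$ are commuting locally nilpotent derivations of $\bar P$ with slices $\bar f_j$. Hence $\bar P=G[\bar f_1,\ldots,\bar f_c]$, where $G$ is their common kernel. By Lemma~\ref{lemma:flat}, the bigraded ring $G$ maps isomorphically onto $\bar R$. Choose homogeneous $s_1,\ldots,s_l\in P$ whose initial forms generate $G$. These initial forms are annihilated by every $\bar\partial_i$, so they do not depend on $y$. This means that
$$
v(\partial^\alpha s_i)+t|\alpha|>v(s_i)
$$
for every $\alpha\ne 0$. The same inequalities hold if we slightly decrease $t$. Thus the images $h_i\in R$ of the $s_i$ satisfy $t(h_i)<t$. But their initial forms generate $\bar R$, so \eqref{equation:generators} contradicts the definition of $t$.
\end{proof}

\begin{lemma}
\label{lemma:small-rank}
Suppose that $\rho=c$, and that $D_j$ has a pole of order $k_0\geqslant 1$ along a prime divisor $B\subset Y$. Then there is an integer $k\geqslant k_0$ such that
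$$
(k-1)(1-\sigma)+\gamma\leqslant k\varepsilon.
$$
If every $\bar\partial_i$ annihilates $\bar P_1$, then this inequality is strict.
\end{lemma}

\begin{proof}
Write $D=D_j$ and $f=\bar f_j$. Fix a nonzero $\ell\in Q_1$, and set $\theta=\ell^{d_j-1}D$. By Lemma~\ref{lemma:pole}, this is a derivation of $\bar P$ of degree $-1$, and every element of $Q_1$ vanishes on $B$. In particular, $B$ is a cone. Let $K_0\subset K$ be the kernel of $D$. Since $\theta$ is locally nilpotent and $Df=1$, we have $K=K_0(f)$ and $\bar P\subset K_0[f]$.

The restriction of $\ord_B$ to $K_0$ is non-trivial, because $\ell\in K_0$. Hence it is divisorial. Let $\eta$ be its Gauss extension to $K$, so that
$$
\eta\Big(\sum b_if^i\Big)=\min_i\ord_B(b_i)\quad\text{for } b_i\in K_0.
$$
Since $\ord_B(f)\geqslant 0$, Taylor's formula gives
\begin{equation}
\label{equation:Taylor}
\eta(s)=\min_{i\geqslant 0}\ord_B\big(D^is\big)\quad\text{for } s\in\bar P.
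\end{equation}
Thus $\eta$ is a homogeneous divisorial valuation. Let us evaluate all terms in \eqref{equation:test}.

Choose $h_1,\ldots,h_{M-1}\in K_0$ and $h_M\in K$ whose initial forms with respect to $\ord_B$ are algebraically independent. Then
$$
D=\frac{Dh_M}{h_M}\cdot h_M\frac{\partial}{\partial h_M}.
$$
Set $k=-\ord_B(Dh_M/h_M)$. By \eqref{equation:log-forms}, we have
\begin{equation}
\label{equation:loss}
\ord_B(Ds)\geqslant\ord_B(s)-k
\end{equation}
for all $s\in K$. In particular, $k\geqslant k_0$. Since $\theta$ preserves $\Omega$, there is $\psi\in K_0$ such that
$$
\Omega=\psi\,\frac{dh_1}{h_1}\wedge\cdots\wedge\frac{dh_{M-1}}{h_{M-1}}\wedge df
=\psi\,\frac{h_M}{Dh_M}\,\frac{dh_1}{h_1}\wedge\cdots\wedge\frac{dh_M}{h_M}.
$$
Applying \eqref{equation:log-forms} to the second expression, we get $1=A(\ord_B)=\ord_B(\psi)+k$. Applying it to the first one, we get
$$
A(\eta)=\eta(\psi f)=\ord_B(\psi)=1-k.
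$$

Next, it follows from \eqref{equation:Taylor} and \eqref{equation:loss} that $\eta\geqslant\ord_B-k\deg_\theta$ on $\bar P$. The elements of $\ell^i\bar P_{m-i}$ vanish along $B$ to order at least $i$, so $MS(\ord_B)\geqslant 1$. Using a basis adapted to both $\ord_B$ and $-\deg_\theta$, and applying Lemma~\ref{lemma:degree}, we obtain
$$
MS(\eta)\geqslant MS(\ord_B)+kMS(-\deg_\theta)\geqslant 1-k.
$$
The last inequality is strict if every $\bar\partial_i$ annihilates $\bar P_1$, since then so does $\theta$.

Finally, \eqref{equation:Taylor} gives $\eta(\bar f_i)\geqslant 0$ for all $i$. We have $\eta(\bar g)\geqslant q$, because $\bar g$ is a form of degree $q$ in elements of $Q_1$. We also have $\eta(\bar z)\geqslant-k$, because $\deg_\theta(\bar z)\leqslant 1$. So \eqref{equation:test} yields
$$
1-k-\gamma+k\varepsilon\geqslant\sigma(1-k),
$$
as required.
\end{proof}

\begin{example}
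\label{example:quadrics}
Both lemmas are sharp. Take $\varepsilon=0$. If $X=\{x_0x_2+x_1x_3=0\}\subset\mathbb{P}^3$ and $v$ is the order of vanishing along the line $\{x_2=x_3=0\}$, then $t=1$ and $\rho=2$, and equality holds in Lemma~\ref{lemma:large-rank}. If $X=\{x_0x_N+x_1^2+\cdots+x_{N-1}^2=0\}$ and $v$ is the order of vanishing at $[1:0:\cdots:0]$, then $t=2$, $\rho=1$ and $D_1=x_0^{-1}\partial/\partial x_N$, and equality holds in Lemma~\ref{lemma:small-rank}. The first example is a surface, but the assumption $n\geqslant 3$ has not been needed so far.
\end{example}

\section{The proofs of Theorems~\ref{theorem:A} and~\ref{theorem:B}}
\label{section:proofs}

\begin{proof}[\bf Proof of Theorem~\ref{theorem:B}]
We may assume that $\delta(X)<1$. Apply the constructions above with $\varepsilon=0$. Then $\lambda=r\delta(X)$ and $\gamma>0$. By Lemmas~\ref{lemma:pole} and~\ref{lemma:small-rank}, we cannot have $\rho=c$. Hence Lemma~\ref{lemma:large-rank} gives $\lambda(1+\kappa)\geqslant n+1$.
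\end{proof}

Thus $X$ is K-semistable if $r\leqslant\mu$. To prove that it is K-stable, we first show that otherwise some hyperplane would vanish to a high order along $v$.

\begin{lemma}
\label{lemma:hyperplane}
Suppose that $r\leqslant\mu$ and $X$ is not K-stable. Then there are a divisorial valuation $v$ on $X$ and a nonzero linear form $z$ such that $A_X(v)=rS(v)$ and $v(z)>\mu S(v)$.
\end{lemma}

\begin{proof}
Apply the constructions above with $\varepsilon=0$. By Theorem~\ref{theorem:B}, we have $\lambda=r$. So $A_X(v)=rS(v)$, $\gamma=0$ and $\sigma(1+\kappa)\leqslant 1$. Hence neither the inequality in Lemma~\ref{lemma:large-rank} nor the one in Lemma~\ref{lemma:small-rank} can be strict. It follows that some $\bar\partial_i$ does not annihilate $\bar P_1$. Since $\bar\partial_i$ has weight $-t$, there is a linear form $z$ with $v(z)=w(z)=t$.

It remains to show that $t>\mu S(v)$. By Lemma~\ref{lemma:flat} and \eqref{equation:PN}, we have
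$$
0\leqslant A_{\mathbb{P}^N}(w)-MS(w)=\kappa t-(n+1-r)S(v)=\kappa\big(t-\mu S(v)\big).
$$
Suppose that $t=\mu S(v)$. Then $w$ is monomial in suitable coordinates $x_0,\ldots,x_N$, so we can identify $\bar P$ with $P$. Moreover, we have $A_X(v)=rS(v)\leqslant t$, which gives
\begin{equation}
\label{equation:weights}
\sum_{i=0}^Nw(x_i)=A_{\mathbb{P}^N}(w)\leqslant(c+1)t.
\end{equation}
By the definition of $w$, all weights $w(x_i)$ lie between $0$ and $t$. The derivation $\bar\partial_i$ equals $\partial/\partial x_i$ if $w(x_i)=t$, and it is zero otherwise. So exactly $\rho$ coordinates have weight $t$. The center $Z$ is the linear subspace cut out by the coordinates of positive weight.

If $\rho>c$, then \eqref{equation:weights} shows that $\rho=c+1$ and that all other weights vanish. Then $Z$ is a linear subspace of dimension $n-1$ contained in $X$. This contradicts the Lefschetz theorem, because $n\geqslant 3$.

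Hence $\rho=c$. Then $J$ has only $c$ nonzero rows, and their determinant is a form of positive degree without zeros on $Z$. So $Z$ is a point. Let $x_0$ be the coordinate of weight zero, and let $x_1,\ldots,x_n$ be the coordinates whose weights lie strictly between $0$ and $t$. We can choose the coordinates $z_1,\ldots,z_c$ of weight $t$ such that
$$
\bar f_j=x_0^{d_j-1}z_j+g_j(x_0,\ldots,x_n).
$$
Then $D_j=x_0^{1-d_j}\partial/\partial z_j$ has a pole of order $d_j-1$, and Lemma~\ref{lemma:small-rank} gives $d_j=2$ for every $j$. Thus $r\leqslant\mu=2$, and $c=n+1-r\geqslant 2$.

By \eqref{equation:weights}, the $n\geqslant 3$ positive weights $w(x_1),\ldots,w(x_n)$ add up to at most $t$. So the only possible quadratic monomials of weight $t$ in $x_0,\ldots,x_n$ are squares of coordinates of weight $\frac{t}{2}$, and there is at most one such coordinate. Therefore, a non-trivial linear combination of $\bar f_1$ and $\bar f_2$ is a product of two linear forms. This is impossible, because $\bar R=\bar P/(\bar f_1,\ldots,\bar f_c)$ is a domain and $\bar R_1=\bar P_1$.
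\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{theorem:A}]
Suppose that $X$ is not K-stable, and take $v$ and $z$ as in Lemma~\ref{lemma:hyperplane}. Choose a rational number $\varepsilon$ such that $0<\varepsilon<1-\frac{r}{n+1}$ and $(X,\varepsilon\,\dv(z))$ is a log Fano pair. For this pair, we have
$$
\lambda\leqslant\frac{A_X(v)-\varepsilon v(z)}{S(v)}<r-\mu\varepsilon.
$$
Hence $\gamma>(\mu-1)\varepsilon\geqslant\varepsilon$. So Sections~\ref{section:extension} and~\ref{section:fields} apply to this pair and to a valuation that computes its stability threshold.

If $\rho=c$, then Lemmas~\ref{lemma:pole} and~\ref{lemma:small-rank} give an integer $k\geqslant 1$ such that
$$
(k-1)(1-\sigma-\varepsilon)+(\gamma-\varepsilon)\leqslant 0.
$$
This is impossible, since $\sigma<\frac{r}{n+1}$ and $\gamma>\varepsilon$. If $\rho>c$, then Lemma~\ref{lemma:large-rank} gives
$$
1-\varepsilon\leqslant\frac{(1+\kappa)\lambda}{n+1}\leqslant\frac{\lambda}{r}<1-\frac{\mu}{r}\,\varepsilon\leqslant 1-\varepsilon,
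$$
which is again a contradiction. Therefore, $X$ is K-stable.
\end{proof}

\end{document}
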